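\documentclass[11pt]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\X}{{\mathfrak X}}
\newcommand{\U}{{\mathfrak U}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\Op}{{\widehat{\mathcal O}^+_X}}
\newcommand{\OCpd}{{\mathcal O\widehat{\mathbb C}^+_{\mathrm{pd}}}}
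\newcommand{\Zp}{{\mathbb Z_p}}
\newcommand{\Qp}{{\mathbb Q_p}}
\newcommand{\rH}{{\mathrm H}}
\newcommand{\rR}{{\mathrm R}}
\newcommand{\Leta}{{\mathrm L}\eta}
\newcommand{\HIG}{{\mathrm{HIG}}}
\newcommand{\Hom}{{\mathrm{Hom}}}
\newcommand{\Sym}{{\mathrm{Sym}}}
\newcommand{\GL}{{\mathrm{GL}}}
\newcommand{\Gd}{{\mathrm{Gd}}}
\newcommand{\can}{{\mathrm{can}}}
\newcommand{\smb}{{\mathrm{sb}}}
\newcommand{\tp}{{\mathrm{top}}}
\newcommand{\pr}{{\mathrm{pr}}}
\newcommand{\pd}{{\mathrm{pd}}}
\newcommand{\dlog}{{\mathrm{dlog}\,}}
\newcommand{\et}{{\mathrm{\acute et}}}
\newcommand{\proet}{{\mathrm{pro\acute et}}}

\begin{document}

\title{The integral $p$-adic Simpson correspondence in all cohomological degrees and its optimal d\'ecalage}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\X$ be a liftable smooth $p$-adic formal scheme over $\cO_C$. We extend the integral $p$-adic Simpson correspondence of Min and Wang to cohomology: if a small $\Op$-representation $\cL$ corresponds to $(\cH,\theta)$, then $\HIG(\cH,\theta)\simeq\Leta_{\rho(\zeta_p-1)}\rR\nu_*\cL$, compatibly with products. This proves their conjecture and removes the truncation from it. We then show that the comparison in degrees $\leq n$ survives division of $\rho(\zeta_p-1)$ by $\epsilon$, for all $\X$ and $\cL$, if and only if $\epsilon^n$ divides $\zeta_p-1$. As an application, we construct smooth projective schemes over $\mathrm W(\overline{\mathbb F}_p)$ for which the $n$-th extension class of the Hodge--Tate complex has order exactly the $p$-part of $n!$.
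\end{abstract}

\tableofcontents

\section{Introduction}

Let $K$ be a complete discretely valued extension of $\Qp$ with perfect residue field, and let $C$ be its completed algebraic closure. The $p$-adic Simpson correspondence, initiated by Faltings \cite{Fal} and developed by Abbes--Gros--Tsuji \cite{AGT}, relates Higgs bundles to generalised representations. For small objects, and after inverting $p$, it also identifies the cohomology of the two sides.

Min and Wang \cite{MW} constructed an integral version. Let $\X$ be a smooth $p$-adic formal scheme over $\cO_C$ with generic fiber $X$, and let $\nu:X_\proet\to\X_\et$ be the projection. Fix a lifting of $\X$ to the square-zero thickening $\mathrm A_2$ of $\cO_C$ attached to $K$. Put $e=\zeta_p-1$, and let $\rho$ be $e$ times a generator of the absolute different of $K$. The main theorem of \cite{MW} says that the functor
\begin{equation}\label{eq:functor}
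(\cH,\theta)\longmapsto\cL=(\cH\otimes\OCpd)^{\theta+\Theta=0},
\end{equation}
defined by a period sheaf $(\OCpd,\Theta)$, is an equivalence from small Higgs bundles on $\X$ to small $\Op$-representations. The same period sheaf was found by Ansch\"utz--Heuer--Le Bras \cite{AHLB}. Sheng--Wang \cite{SW} extended the equivalence to Hitchin-small objects and to semi-stable reduction.

Less is known about integral cohomology. There is a natural morphism
\[\can:\HIG(\cH,\theta)\to\rR\nu_*\cL,\]
and \cite[Question 1.3]{MW} asks whether the Higgs complex is quasi-isomorphic to $\Leta_{\rho e}\rR\nu_*\cL$. This is proved after applying $\tau^{\leq1}$ in \cite[Theorem 1.5]{MW} and \cite{SW}, and after applying $\tau^{\leq p-1}$ for trivial coefficients. By analogy with Ogus--Vologodsky \cite{OV}, it is predicted in \cite[Conjecture 1.6]{MW} after applying $\tau^{\leq p-r}$. Here $r$ is the nilpotency length of $e\theta$ modulo $p$, that is, the least $r\geq1$ such that all products of $r$ components of $e\theta$ vanish modulo $p$.

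In this paper we prove the comparison in all degrees, and we determine exactly how much d\'ecalage it needs in each range of degrees. We treat only the case of good reduction.

\subsection{Main results}
\subsubsection{Comparison in all degrees}

Call a Higgs bundle \emph{topologically nilpotent} if the monomials in the local components of $\theta$ tend to $0$. Every small Higgs bundle in the sense of \cite{MW} has this property. For such a bundle, $\cL$ denotes the sheaf \eqref{eq:functor}.

\begin{thm}\label{thm:A}
Let $\X$ be a smooth $p$-adic formal scheme over $\cO_C$ with a fixed $\mathrm A_2$-lifting. For every topologically nilpotent Higgs bundle $(\cH,\theta)$ on $\X$, the morphism $\can$ factors through a quasi-isomorphism
\[\HIG(\cH,\theta)\xrightarrow{\ \simeq\ }\Leta_{\rho e}\rR\nu_*\cL,\]
which is functorial and compatible with cup products. In particular, for two such bundles and every $i\geq0$ there is an isomorphism
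\[\rH^i\big(\X,\HIG(\cH^\vee\otimes\cH')\big)\cong\rH^i\big(\X,\Leta_{\rho e}\rR\nu_*(\cL^\vee\otimes\cL')\big),\]
and these isomorphisms are compatible with composition.
\end{thm}

The case $i=0$ is the full faithfulness in \cite[Theorem 1.1]{MW}. Theorem \ref{thm:A} answers Question 1.3 and proves Conjecture 1.6 of that paper. The difficulty pointed out there is that $\Leta$ is not exact. We get around it by observing that, locally on $\X$, the Poincar\'e lemma for $\OCpd$ splits modulo $\rho e$.

\subsubsection{The optimal d\'ecalage}

The Hodge--Tate complex of \cite{BMS} is defined with $\Leta_e$, so one would like to replace $\rho e$ by an element of smaller valuation. Let $\epsilon\in\cO_C$ divide $\rho$, and put $f=\rho e/\epsilon$. On a chart, $\Leta_f\rR\nu_*\cL$ is computed by the Higgs complex of $\epsilon\theta$ (see the proofs of \cite[Lemma 4.14 and Theorem 5.2]{MW}). This leads to the following definition.

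\begin{dfn}\label{dfn:comparison}
An \emph{$\epsilon$-comparison in degrees $\leq n$} for $(\cH,\theta)$ is an isomorphism
\[\psi:\tau^{\leq n}\HIG(\cH,\epsilon\theta)\to\tau^{\leq n}\Leta_{\rho e/\epsilon}\rR\nu_*\cL\]
in $D(\X)$ such that the composite
\[\tau^{\leq n}\HIG(\cH,\theta)\xrightarrow{\epsilon^\bullet}\tau^{\leq n}\HIG(\cH,\epsilon\theta)\xrightarrow{\psi}\tau^{\leq n}\Leta_{\rho e/\epsilon}\rR\nu_*\cL\to\rR\nu_*\cL\]
agrees with $\can$ on cohomology sheaves. Here $\epsilon^\bullet$ is multiplication by $\epsilon^i$ in degree $i$.
\end{dfn}

\begin{thm}\label{thm:B}
Fix $K$, an integer $n\geq1$ and a divisor $\epsilon\in\cO_C$ of $\rho$.
\begin{enumerate}
\item[(1)] If $\epsilon^n\mid e$, then every topologically nilpotent Higgs bundle on every lifted $\X$ has an $\epsilon$-comparison in degrees $\leq n$. If $\epsilon^n\nmid e$, then some small Higgs bundle on some projective lifted $\X$ of dimension $n+1$ has none.
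\item[(2)] The complex $\tau^{\leq n}\Leta_{\rho e/\epsilon}\rR\nu_*\Op$ is the direct sum of its shifted cohomology sheaves for every liftable $\X$ if and only if $\epsilon^i\mid e^i/i!$ for all $1\leq i\leq n$.
\item[(3)] Let $1\leq r\leq p-1$. If $\theta$ is topologically nilpotent and $e\theta$ has nilpotency length $r$ modulo $p$, then there is an $e$-comparison
\[\tau^{\leq p-r}\HIG(\cH,e\theta)\simeq\tau^{\leq p-r}\Leta_\rho\rR\nu_*\cL.\]
For each such $r$, some small Higgs bundle with this nilpotency length has no $e$-comparison in degrees $\leq p-r+1$.
\end{enumerate}
\end{thm}

If $i$ is a power of $p$, then $e^i/i!$ has the same valuation as $e$. So by Item (2), the element $\rho e$ in Theorem \ref{thm:A} is optimal for every $p$ and $K$, even for trivial coefficients and even if one asks only for an abstract quasi-isomorphism.

\begin{rmk}
Item (3) settles \cite[Question 5.11]{MW}, which asks for a quasi-isomorphism $\tau^{\leq p-r}\HIG(\cH,\theta)\simeq\tau^{\leq p-r}\Leta_e\rR\nu_*\cL$. Two changes to that formulation are forced. First, $\theta$ must be rescaled. For $\rho=e$ and $(\cO_\X,p\,\dlog T)$ on the one-dimensional torus, the first cohomology sheaves of its two sides are $\cO_\X/p$ and $\cO_\X/ep$. Second, for ramified $K$ one needs $\Leta_\rho$ in place of $\Leta_e$, by Item (2) with $n=1$.

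For trivial coefficients on formal schemes defined over the Witt vectors, the existence part of Item (3) is due to Min \cite[Theorem 4.1]{Min}. Tsuji announced a comparison in degrees $\leq p-1-r$ for his Higgs crystals; see \cite[Remark 5.4]{MW}.
\end{rmk}

The examples behind Theorem \ref{thm:B} also give the following.

\begin{cor}\label{cor:C}
For every $n\geq1$ there is a smooth projective scheme of relative dimension $n+1$ over $\mathrm W(\overline{\mathbb F}_p)$ with the following property. Let $\X$ be the associated formal scheme over $\cO_C$, and let $\widetilde\Omega=\Leta_e\rR\nu_*\Op$. Then the connecting morphism $\mathcal H^n(\widetilde\Omega)[-n]\to(\tau^{\leq n-1}\widetilde\Omega)[1]$ has additive order exactly $p^{\nu_p(n!)}$.
\end{cor}

That $n!$ kills this class is the antisymmetrization argument of Deligne--Illusie \cite{DI}. For $n=p$, non-vanishing examples are due to Petrov \cite{Pet}; compare \cite[Remark 5.3]{MW}. We follow him in approximating the classifying stack of a semidirect product of a connected finite flat group scheme with a finite linear group. We detect the obstruction by a different method, which works in every degree. It combines the period of a Lubin--Tate group of large height with a divisibility theorem for the cohomology of finite affine groups.

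\subsection{Organization}
In \S\ref{sec:period} we construct a family of resolutions of $\Op$ which includes the one given by $\OCpd$. In \S\ref{sec:comparison} we use them to prove Theorem \ref{thm:A} and the existence statements of Theorem \ref{thm:B}. The group cohomology calculation is in \S\ref{sec:group}. In \S\ref{sec:optimal} we construct the examples, finish the proof of Theorem \ref{thm:B} and prove Corollary \ref{cor:C}.

\subsection{Notations}\label{ssec:notation}
The valuation is normalised by $\nu_p(p)=1$, and almost mathematics refers to the maximal ideal $\mathfrak m_C$. We write $a^{[j]}$ for divided powers and use multi-indices. As in \cite{MW}, $\mathrm A_2$ is the quotient of $\mathrm A_{\inf}\otimes_{\mathrm W(\kappa)}\cO_K$ by the square of the kernel of its map to $\cO_C$, where $\kappa$ is the residue field of $K$. The kernel of $\mathrm A_2\to\cO_C$ is $\rho^{-1}\cO_C(1)$. We fix a basis $t$ of $\Zp(1)$, and we use $\rho/t$ to identify the sheaf $\rho\widehat\Omega^1_\X(-1)$ of \cite{MW} with $\Omega^1:=\widehat\Omega^1_\X$. A Higgs field $\theta:\cH\to\cH\otimes\Omega^1$ is then \emph{small} if it is divisible by an element of $\mathfrak m_C$.

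A \emph{chart} is an affine $\U=\mathrm{Spf}(R)\in\X_\et$ with an \'etale map to a formal torus with coordinates $T_1,\dots,T_d$. Its generic fiber is $U$. Adjoining all $T_i^{1/p^j}$ gives a cover $U_\infty\to U$ with Galois group $\Gamma=\bigoplus_i\Zp\gamma_i$. Cohomology on $X$ and $U$ is pro-\'etale unless stated otherwise.

For a complex $N$ of $f$-torsion free sheaves in degrees $\geq0$, let $\eta_fN\subset N$ be the subcomplex with terms $\{x\in f^iN^i\mid dx\in f^{i+1}N^{i+1}\}$. We use the following known facts.
\begin{enumerate}
\item[(a)] One has $\mathcal H^i(\eta_fN)\cong\mathcal H^i(N)/\mathcal H^i(N)[f]$, and the map to $\mathcal H^i(N)$ is multiplication by $f^i$. There is a natural chain map from $\eta_fN/f$ to the Bockstein complex $\mathcal H^\bullet(N/f)$, and it is a quasi-isomorphism \cite[Lemma 6.4, Proposition 6.12]{BMS}.
\item[(b)] Let $0\neq f\in\mathfrak m_C$, and let $N\to N'$ be an almost quasi-isomorphism in $D(\cO_C)$. Suppose that no $\rH^i(N)$ and no $\rH^i(N)/f$ contains a non-zero element killed by $\mathfrak m_C$. Then $\Leta_fN\simeq\Leta_fN'$ \cite[Lemma 8.11]{BMS}.
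\item[(c)] There is a surjection of graded $\cO_\X$-algebras
\[\smb:\rR^\bullet\nu_*\Op\to\Omega^\bullet\]
whose kernel is the $e$-torsion, and which sends the Kummer class of a unit $u$ to $\dlog u$ (\cite[\S8]{BMS} and \cite[Lemma 3.24]{Sch2}). We call it the \emph{symbol}.
\end{enumerate}

\section{The period complexes $\cB^\bullet_\lambda$}\label{sec:period}

In this section $\X$ has a fixed lifting, $\lambda\in\cO_C$ divides $e$, and $f=\rho\lambda$. We construct a resolution $\cB^\bullet_\lambda$ of $\Op$ adapted to $\Leta_f$.

\subsection{The construction}
The lifting determines the integral Faltings extension
\begin{equation}\label{eq:Faltings}
0\to\Op\to\cE\to\Op\otimes\Omega^1\to0.
\end{equation}
By \cite[Lemma 2.5]{MW}, on a chart the forms $\dlog T_i$ have lifts $y_i\in\cE(U_\infty)$ with
\begin{equation}\label{eq:action}
\gamma_j(y_i)=y_i+\rho\,\delta_{ij}.
\end{equation}
Let $\cC$ be the $p$-adic completion of the quotient of $\Sym\,\cE$ which identifies $1\in\Op\subset\cE$ with the unit. Choose a local basis $\omega_1,\dots,\omega_d$ of $\Omega^1$ and a local splitting $\sigma$ of \eqref{eq:Faltings}, and put $y_i=\sigma(\omega_i)$. Then $\cC=\Op\langle y_1,\dots,y_d\rangle$. The derivation $\nabla=\sum_i\frac{\partial}{\partial y_i}\otimes\omega_i$ does not depend on these choices.

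Put $b_0=1$, and choose $b_m\in\cO_C$ with
\[\nu_p(b_m)=\max_{0\leq j\leq m}\nu_p(j!/\lambda^j).\]
Since $j!\,j'!$ divides $(j+j')!$, we have
\begin{equation}\label{eq:super}
b_m\lambda^j/j!\in b_{m-j}\cO_C\qquad(0\leq j\leq m).
\end{equation}

\begin{dfn}
Put $w_i=\lambda y_i$. Let $\cB^i_\lambda\subset\cC\otimes\Omega^i$ be the $p$-completed free $\Op$-module on the sections
\begin{equation}\label{eq:basis}
b_{|J|+i}\,w^{[J]}\omega_I\qquad(J\in\mathbb N^d,\ I\subset\{1,\dots,d\},\ |I|=i).
\end{equation}
We call $|J|+i$ the \emph{weight} of this section. The differential of $\cB_\lambda^\bullet$ is $\mathrm d=\lambda^{-1}\nabla=\sum_j\frac{\partial}{\partial w_j}\,\omega_j\wedge$.
\end{dfn}

The sections \eqref{eq:basis} lie in $\cC\otimes\Omega^i$ by \eqref{eq:super}. A change of the basis $\omega_i$ preserves their span in each weight. A change of $\sigma$ replaces $w_i$ by $w_i+\lambda c_i$ with $c_i\in\Op$. It changes a basis element of weight $m$ by basis elements of weights $m-j$, $j\geq1$, with coefficients divisible by $b_m\lambda^j/(b_{m-j}\,j!)$. By \eqref{eq:super} again, $\cB^\bullet_\lambda$ is therefore a well-defined complex on $X_\proet$.

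For $\lambda=e$ all the $b_m$ are units, and $\cB_e^\bullet$ is the Higgs complex of $(\OCpd,\Theta)$, by \cite[Corollary 2.6, Proposition 2.10]{MW}.

\subsection{Local description}
Fix a chart and take the $y_i$ of \eqref{eq:action}, so that $\gamma_j(w_i)=w_i+f\delta_{ij}$. As $e\mid f$, we have $f^{[j]}\in f\cO_C$ for all $j\geq1$. Hence the algebra $\Op[w_1,\dots,w_d]^\wedge_\pd$ on $U_\infty$ descends to an algebra $\cD$ on $U$. Unlike $\cB_\lambda^\bullet$, it depends on the chart. Its de Rham complex $\cD^\bullet=(\cD\otimes\Omega^\bullet,\mathrm d)$ contains $\cB^\bullet_\lambda|_U$.

\begin{prop}\label{prop:split}
The augmented complexes $\Op\to\cB^\bullet_\lambda$ and $\Op\to\cD^\bullet$ are $\Op$-linearly contractible on $U_\infty$. Their reductions modulo $f$ are $\Op$-linearly contractible on $U$.
\end{prop}
\begin{proof}
In one variable, $w^{[j]}\omega\mapsto w^{[j+1]}$ contracts the augmented divided power de Rham complex. Taking tensor products gives a contraction in $d$ variables which preserves weights and has an integer matrix in the basis $w^{[J]}\omega_I$. The basis \eqref{eq:basis} is obtained by rescaling each weight, so the same matrix contracts $\Op\to\cB_\lambda^\bullet$.

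For the second assertion, it suffices to show that both bases are $\Gamma$-invariant modulo $f$. They then descend to $U$ modulo $f$, and so do the contractions. For $\cD^\bullet$ this follows from $f^{[j]}\in f\cO_C$. For $\cB^\bullet_\lambda$ we need
\[\frac{b_mf^j}{b_{m-j}\,j!}\in f\cO_C\qquad(1\leq j\leq m).\]
This is clear for $j=1$. For $j\geq2$ the element lies in $\rho^j\cO_C$ by \eqref{eq:super}, and $f\mid\rho^2$.
\end{proof}

For $\lambda=e$, the next lemma is contained in \cite[\S4]{MW}.

\begin{lem}\label{lem:acyclic}
One has $\rH^0(U,\cD)=R$, and $f$ kills $\rH^i(U,\cD)$ for $i>0$.
\end{lem}
\begin{proof}
On $U_\infty$, the sheaf $\cD$ is a completed direct sum of copies of $\Op$. So the map from the Koszul complex $N=\mathrm K(\cD(U_\infty);\gamma_1-1,\dots,\gamma_d-1)$ to $\rR\Gamma(U,\cD)$ is an almost quasi-isomorphism, by \cite[Lemmas 4.10 and 5.6]{Sch1} as in \cite[Lemma 4.15]{MW}.

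We have $\cD(U_\infty)=\widehat\bigoplus_\alpha R[w]^\wedge_\pd T^\alpha$, where $\alpha$ runs through $(\mathbb Z[1/p]\cap[0,1))^d$. Each summand is a module over $R[[\partial_1,\dots,\partial_d]]$, with $\partial_i=\partial/\partial w_i$. On it $\gamma_i$ acts by $\zeta^{\alpha_i}\exp(f\partial_i)$, where $\zeta^{\alpha_i}$ is a root of unity whose order is the denominator of $\alpha_i$. Up to a unit of this power series ring, $\gamma_i-1$ equals $f\partial_i$ if $\alpha_i=0$, and equals $\zeta^{\alpha_i}-1$ otherwise.

So the $\alpha$-summand of $N$ is isomorphic to a complex $N_\alpha$ with its differential multiplied by a divisor $a_\alpha$ of $f$. For $\alpha=0$, we take $a_0=f$, and $N_0$ is the divided power de Rham complex of $R[w]^\wedge_\pd$ over $R$. For $\alpha\neq0$, we take for $a_\alpha$ one of the $\zeta^{\alpha_i}-1$ of least valuation, and $N_\alpha$ is contractible.

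It follows that $\rH^0(N)=R$ and $\rH^i(N)=\bigoplus_\alpha Z^i_\alpha/a_\alpha$ for $i>0$. Here $Z^i_\alpha$ is the module of cocycles of $N_\alpha$, a direct summand of $N^i_\alpha$. The ring $R$ is a completed free $\cO_C$-module \cite[Lemma 8.10]{BMS}. Hence these groups and their quotients by $f$ have no non-zero element killed by $\mathfrak m_C$. By \S\ref{ssec:notation}(a) and (b), we get $\Leta_f\rR\Gamma(U,\cD)\simeq R$, which is the assertion.
\end{proof}

\section{The cohomological comparison}\label{sec:comparison}

We keep $\lambda$, $f=\rho\lambda$ and $b_m$ as in \S\ref{sec:period}. All our existence statements come from one theorem, which also allows some coefficients that are not small.

\begin{dfn}
Let $n\geq0$. A Higgs bundle $(\cH,\vartheta)$ is \emph{$(\lambda,n)$-convergent} if, writing locally $\vartheta=\sum_i\vartheta_i\otimes\omega_i$, the endomorphisms $\vartheta^J/b_{|J|+n}$ are integral for all $J\in\mathbb N^d$ and tend to $0$ as $|J|\to\infty$. For such a bundle we put
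\[\cL_\lambda(\cH,\vartheta)=(\cH\otimes\cC)^{\lambda\vartheta+\nabla=0}.\]
\end{dfn}

Write $\cL=\cL_\lambda(\cH,\vartheta)$. Given a local splitting $\sigma$, the series
\[\ell_\sigma=\exp\Big(-\sum_i\vartheta_iw_i\Big)=\sum_J(-1)^{|J|}\vartheta^Jw^{[J]}\]
and its inverse have entries in $\cB^0_\lambda\subset\cC$, and $(\lambda\vartheta+\nabla)\ell_\sigma=\ell_\sigma\nabla$. So $\ell_\sigma$ maps $\cH\otimes\Op$ isomorphically onto $\cL$. In particular, $\cL$ is locally free and lies in $\cH\otimes\cB^0_\lambda$, and its formation commutes with tensor products and duals. Moreover, $(\cL\otimes\cC,\nabla)=(\cH\otimes\cC,\lambda\vartheta+\nabla)$. Under this identification, a section $h$ of $\cH$ is
\begin{equation}\label{eq:taylor}
h=\sum_J\ell_\sigma(\vartheta^Jh)\otimes w^{[J]}.
\end{equation}
Hence $\cH\otimes\Omega^i\subset\nu_*(\cL\otimes\cB^i_\lambda)$ for $i\leq n$, and we obtain a chain map
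\begin{equation}\label{eq:inclusion}
\tau^{\leq n}\HIG(\cH,\vartheta)\to\nu_*(\cL\otimes\cB_\lambda^\bullet).
\end{equation}
As $\cL\otimes\cB^\bullet_\lambda$ resolves $\cL$, it induces a morphism $\tau^{\leq n}\HIG(\cH,\vartheta)\to\rR\nu_*\cL$. For $\lambda=e$ and $n\geq d$, this is the definition of $\can$ in \cite[Corollary 4.5]{MW}.

\begin{thm}\label{thm:general}
If $(\cH,\vartheta)$ is $(\lambda,n)$-convergent, then this morphism factors through a functorial quasi-isomorphism
\[\tau^{\leq n}\HIG(\cH,\vartheta)\xrightarrow{\ \simeq\ }\tau^{\leq n}\Leta_{\rho\lambda}\rR\nu_*\cL_\lambda(\cH,\vartheta).\]
\end{thm}

\subsection{An exactness property of d\'ecalage}
The topos of $X_\proet$ is locally coherent \cite[Proposition 3.12]{Sch1}, so it has enough points by Deligne's theorem. Fix a conservative family of points, and use the induced family on each $U$. For an $\Op$-module $\cF$, let $\Gd(\cF)$ be $\nu_*$ of its cosimplicial Godement resolution. Then $\Gd$ is an exact functor to complexes of $\cO_\X$-modules, and it represents $\rR\nu_*$.

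If $\cF$ is $p$-torsion free, so is $\Gd(\cF)$, and we put $\Phi(\cF)=\eta_f\Gd(\cF)$. This complex represents $\Leta_f\rR\nu_*\cF$, and its sheaf of $0$-cocycles is $\nu_*\cF$. For a bounded complex $\cF^\bullet$ of such sheaves, let $\Phi(\cF^\bullet)$ be the total complex of the $\Phi(\cF^i)$. Thus $\eta_f$ is applied to each term separately.

The following lemma is a variant of the exactness criterion for $\Leta$ in \cite[\S5]{Bha}.

\begin{lem}\label{lem:exact}
Let $\cF^\bullet$ be a bounded acyclic complex of $p$-torsion free $\Op$-modules. Suppose that $\X$ is covered by charts such that $\cF^\bullet/f$ is contractible on each $U$. Then $\Phi(\cF^\bullet)$ is acyclic.
\end{lem}
\begin{proof}
By \S\ref{ssec:notation}(a), $\Phi(\cF^\bullet)/f$ is quasi-isomorphic to the total complex of a double complex with terms $\rR^j\nu_*(\cF^i/f)$. For fixed $j$, these terms form a locally contractible complex. So $\Phi(\cF^\bullet)/f$ is acyclic, and $f$ acts invertibly on the cohomology sheaves of $\Phi(\cF^\bullet)$. They therefore agree with those of $\Phi(\cF^\bullet)[1/f]=\mathrm{Tot}\,\Gd(\cF^\bullet)[1/f]$, which is acyclic.
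\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Consider the chain maps
\begin{equation}\label{eq:zigzag}
\tau^{\leq n}\HIG(\cH,\vartheta)\longrightarrow\Phi(\cL\otimes\cB^\bullet_\lambda)\longleftarrow\Phi(\cL),
\end{equation}
where the first one comes from \eqref{eq:inclusion}. The contractions of Proposition \ref{prop:split} can be tensored with $\cL$. So the second map is a quasi-isomorphism, by Lemma \ref{lem:exact}. As $\Phi\subset\Gd$, this gives the required factorisation.

It remains to show that the first map induces an isomorphism on $\mathcal H^i$ for $i\leq n$. We may work on a chart. There $\Phi(\cL)\to\Phi(\cL\otimes\cD^\bullet)$ is a quasi-isomorphism for the same reason, so we may replace $\cB_\lambda^\bullet$ by $\cD^\bullet$. The series $\ell_\sigma$ is invertible over $\cD$. Hence the inclusion $\cL\subset\cH\otimes\cD$ induces an isomorphism
\[(\cL\otimes\cD^\bullet,\mathrm d)\cong(\cH\otimes\cD\otimes\Omega^\bullet,\vartheta+\mathrm d).\]
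By \eqref{eq:taylor}, our map becomes $h\otimes\omega\mapsto h\otimes1\otimes\omega$. This formula defines a map on the whole Higgs complex. Lemma \ref{lem:acyclic} applies to every affine \'etale over $\U$, so $\cO_\U\to\Phi(\cD)$ is a quasi-isomorphism. Then so is each map $\cH\otimes\Omega^i\to\Phi(\cH\otimes\cD\otimes\Omega^i)$, and hence so is $\HIG(\cH,\vartheta)\to\Phi(\cL\otimes\cD^\bullet)$.
\end{proof}

\subsection{Proof of the existence statements}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Take $\lambda=e$. A topologically nilpotent Higgs bundle is $(e,n)$-convergent for every $n$, and $\cL_e(\cH,\theta)$ is the sheaf \eqref{eq:functor}. So Theorem \ref{thm:general} gives the quasi-isomorphism.

The complex $\cB^\bullet_e$ is a differential graded algebra. The Alexander--Whitney product on Godement resolutions is associative, and it preserves the subcomplexes $\eta_f$ by the Leibniz rule. Both maps in \eqref{eq:zigzag} respect the resulting products. The last assertion of the theorem follows by applying this to $\cH^\vee\otimes\cH'$.
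\end{proof}

For trivial coefficients, $\can$ sends $\dlog T_i=\mathrm d w_i$ to $\pm\rho e$ times the Kummer class of $T_i$, because $\gamma_j(w_i)-w_i=\rho e\,\delta_{ij}$. By multiplicativity,
\begin{equation}\label{eq:symbol}
\smb(\can(\omega))=\pm(\rho e)^i\omega\qquad(\omega\in\Omega^i),
\end{equation}
with a sign depending only on $i$.

\begin{proof}[Proof of the existence statements in Theorem \ref{thm:B}]
In each case $\epsilon\mid e$. Put $\lambda=e/\epsilon$ and $\vartheta=\epsilon\theta$, and suppose for the moment that $(\cH,\vartheta)$ is $(\lambda,n)$-convergent. Since $\lambda\vartheta=e\theta$, we have $\cL_\lambda(\cH,\vartheta)=\cL$. The estimate $\nu_p(j!)\leq(j-1)/(p-1)$ gives
\begin{equation}\label{eq:estimate}
\nu_p(j!/\lambda^j)\leq j\,\nu_p(\epsilon)-\nu_p(e)\qquad(j\geq1).
\end{equation}
In particular $b_m\mid\epsilon^m$. So $\epsilon^\bullet$ is a morphism of resolutions $\cB_e^\bullet\to\cB_\lambda^\bullet$, and it is compatible with \eqref{eq:inclusion}. The quasi-isomorphism of Theorem \ref{thm:general} is therefore an $\epsilon$-comparison. It remains to check convergence in the three cases.

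(1) If $\epsilon^n\mid e$, then \eqref{eq:estimate} gives $b_{k+n}\mid\epsilon^k$ for all $k\geq0$. Hence $\vartheta^J/b_{|J|+n}\in\cO_C\cdot\theta^J$.

(2) For $\theta=0$, convergence means that $b_n$ is a unit. This is the stated divisibility condition.

(3) Here $\lambda=1$ and $n=p-r$, and we may take $b_m=m!$. Let $|J|=k$ and $a=\nu_p((k+n)!)$. If $a\geq1$, then
\[k\geq a(p-1)+1-n=(a-1)(p-1)+r\geq ar.\]
Thus $p^a$ divides $\vartheta^J$. Finally, $\vartheta^J/(k+n)!$ lies in $e^{-n}\cO_C\cdot\theta^J$, so it tends to $0$.
\end{proof}

\section{Cohomology of finite affine groups}\label{sec:group}

This section contains the calculation to which the non-existence statements will be reduced. Fix $n\geq1$ and $k\geq0$, and put $m=n+k$. Let $F\subset C$ be a finite extension of $\Qp$ whose residue field has $q=p^h$ elements. For $s\geq1$, put
\[\Lambda=(\cO_F/p^{2s})^n,\qquad G=\GL_n(\cO_F/p^{2s}),\qquad Q=\Lambda\rtimes G,\qquad A=\cO_C/p^s.\]
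We view $Q$ as the group of affine transformations of $\Lambda$. Let $V=\Hom_{\cO_F}(\Lambda,A)$, with basis the coordinates $x_1,\dots,x_n$. Let $P_k$ be the module of polynomials of degree $\leq k$ in the $x_i$ over $A$, on which $Q$ acts by substitution. Put
\[Z=\Gamma^kV\otimes\wedge^nV,\qquad M=\Hom_A(Z,P_k),\qquad dx=x_1\wedge\dots\wedge x_n,\]
where $\Gamma^k$ is the divided power functor.

Let $\tp:M\to A$ send a map to the coefficient of $x_1^k$ in its value on $x_1^{[k]}\otimes dx$. This is $\Lambda$-invariant, so it induces
\[\tp:\rH^n(Q,M)\to\rH^n(\Lambda,A).\]
We also regard the $x_i$ as classes in $\rH^1(\Lambda,A)$. A \emph{constant} is a non-zero element of $\cO_C$ which may depend on $F$, $n$ and $k$, but not on $s$.

\begin{prop}\label{prop:group}
Assume that $h>m+n$ and $p\nmid\binom{m-1}{k}$. There is a constant $c$ such that:
\begin{enumerate}
\item[(1)] $c$ kills $\rH^i(Q,M)$ for $i<n$;
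\item[(2)] for every $\xi\in\rH^n(Q,M)$ there is an $a\in\cO_C$ with
\[c\cdot\tp(\xi)=c\cdot a\,\frac{m!}{k!}\;x_1\cup\dots\cup x_n.\]
\end{enumerate}
Moreover, $\rH^1(Q,V^\vee)$ is generated by the class of the extension $0\to A\to P_1\to V\to0$.
\end{prop}

The constant occurs on both sides in Item (2), so it causes no loss of divisibility once $s$ is large.

\subsection{A cocycle and a dual cycle}
We use integration over simplices, as in \cite{Dup}. For $u_0,\dots,u_n\in\Lambda$, define $\Xi(u_0,\dots,u_n)\in M$ by
\[\Xi(u_0,\dots,u_n)(x^{[J]}\otimes dx)=m!\int_{[u_0,\dots,u_n]}(x-u)^{[J]}\,du\qquad(|J|=k).\]
The integral is first computed with indeterminate vertices. In barycentric coordinates one has $\int\prod_it_i^{k_i}=\prod_ik_i!/m!$ when $\sum_ik_i=k$. So the right hand side equals
\[\det(u_1-u_0,\dots,u_n-u_0)\sum_{J_0+\dots+J_n=J}\ \prod_{i=0}^n\frac{|J_i|!}{J_i!}(x-u_i)^{J_i},\]
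a polynomial with integer coefficients, which we evaluate in $A$.

The change of variables formula and Stokes' theorem give polynomial identities. They say that $\Xi$ is a $Q$-equivariant cocycle on the standard resolution $A[\Lambda^{\bullet+1}]$ of $A$. It thus defines a class $\Xi\in\rH^n(Q,M)$. The cocycle
\[\det(u_1-u_0,\dots,u_n-u_0)=\det(u_1-u_0,u_2-u_1,\dots,u_n-u_{n-1})\]
is the alternating sum of the cup products of the $x_i$ in all orders. Its class on $\Lambda$ is $n!\,x_1\cup\dots\cup x_n$. As the standard simplex has volume $1/n!$, we get
\begin{equation}\label{eq:top}
\tp(\Xi)=\frac{m!}{k!}\;x_1\cup\dots\cup x_n.
\end{equation}

\begin{lem}\label{lem:cycle}
If $h>m+n$, there is a class $z\in\rH_n(Q,M^\vee)$ with $\langle\Xi,z\rangle=\pm\binom{m-1}{k}$.
\end{lem}
\begin{proof}
Let $o_0=0$, and let $o_1,\dots,o_n$ be the standard basis of $\Lambda$. Put $x_0=x_1+\dots+x_n$ and
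\[\phi=(x_0^{[k]}\otimes dx)\otimes\mathrm{ev}_{o_0}\in Z\otimes P_k^\vee=M^\vee.\]
Slicing the standard simplex by the values of $x_0$ gives
\begin{equation}\label{eq:value}
\phi(\Xi(o_0,\dots,o_n))=(-1)^k\frac{m!}{k!}\int_0^1\frac{t^{m-1}}{(n-1)!}\,dt=(-1)^k\binom{m-1}{k}.
\end{equation}
For a non-empty $\Sigma\subset\{0,\dots,n\}$, let $Q_\Sigma$ be the subgroup fixing $o_i$ for all $i\in\Sigma$. Let $N_\Sigma\subset M^\vee$ be the $A[Q_\Sigma]$-submodule generated by $\phi$. We claim that
\begin{equation}\label{eq:vanishing}
\rH_j(Q_\Sigma,N_\Sigma)=0\qquad\text{if }|\Sigma|\leq n\text{ and }j\leq n.
\end{equation}

To prove this we use Quillen's weight argument \cite{Qui}. Move the origin to a vertex in $\Sigma$. Write $\Lambda=\Lambda_\Sigma\oplus\Lambda'$, where $\Lambda_\Sigma$ is spanned by the face $\Sigma$ and $\Lambda'$ has rank $l=n+1-|\Sigma|$. Then $1\leq l\leq n$, and $Q_\Sigma=B\rtimes\GL(\Lambda')$ with $B=\Hom(\Lambda',\Lambda_\Sigma)$. Let $\mu_{q-1}\subset\GL(\Lambda')$ be the Teichm\"uller scalars, and say that the character $\zeta\mapsto\zeta^a$ has weight $a$. Then $V$ has weights in $\{0,-1\}$, the line $\wedge^nV$ has weight $-l$, and $P_k^\vee$ has weights in $[0,k]$.

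If $0\in\Sigma$, then $N_\Sigma\subset Z\otimes\mathrm{ev}_{o_0}$. If $0\notin\Sigma$, then $x_0$ lies in the annihilator $V'\subset V$ of $\Lambda_\Sigma$, which is $Q_\Sigma$-stable of weight $-1$. In that case $N_\Sigma\subset\Gamma^kV'\otimes\wedge^nV\otimes P_k^\vee$. In both cases the weights of $N_\Sigma$ lie in $[-k-l,-l]\subset[-m,-1]$.

The module $N_\Sigma$ is the flat base change of a finite module over $\cO_F/p^s$. The composition factors of that module under $B\rtimes\mu_{q-1}$ are copies of $\mathbb F_q$, with trivial $B$-action and with weights in $[-m,-1]$. The group $B$ has a filtration whose graded pieces are $\mathbb F_q$-vector spaces on which $\zeta$ acts by $\zeta^{-1}$. So each weight of $\rH_j(B,\mathbb F_q)$ is minus a sum of at most $j$ powers of $p$.

Consequently, for $j\leq n$, each weight of $\rH_j(B,N_\Sigma)$ is minus a non-empty sum of at most $m+n$ powers of $p$. Such a sum is not divisible by $p^h-1$, because a positive multiple of $p^h-1$ has digit sum at least $h(p-1)$ in base $p$. Thus $\rH_j(B\rtimes\mu_{q-1},N_\Sigma)=0$ for $j\leq n$. This subgroup is normal in $Q_\Sigma$, so \eqref{eq:vanishing} follows.

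For $\Sigma'\subset\Sigma$ we have $Q_\Sigma\subset Q_{\Sigma'}$ and $N_\Sigma\subset N_{\Sigma'}$. So the modules
\[C_i=\bigoplus_{|\Sigma|=i+1}A[Q]\otimes_{A[Q_\Sigma]}N_\Sigma\qquad(0\leq i\leq n)\]
form a complex under the simplicial differential. There is an equivariant chain map
\[C_\bullet\to A[\Lambda^{\bullet+1}]\otimes M^\vee,\qquad g\otimes\phi'\mapsto(go_i)_{i\in\Sigma}\otimes g\phi',\]
whose target resolves $M^\vee$. By Shapiro's lemma and \eqref{eq:vanishing}, the map $\rH_n(Q,C_\bullet)\to\rH_0(Q,C_n)=A\phi$ is surjective. Let $z$ be the image in $\rH_n(Q,M^\vee)$ of a lift of $\phi$. Pairing with the cocycle $\Xi$ factors through the quotient $C_n[n]$ of $C_\bullet$. Hence $\langle\Xi,z\rangle$ is given by \eqref{eq:value}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:group}}
Put $\Lambda^*=\Hom_{\mathbb Z}(\Lambda,A)$. The group $\Lambda$ is free over $\mathbb Z/p^{2s}$, so there is a $G$-equivariant isomorphism
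\[\rH^b(\Lambda,A)=\bigoplus_{i+2i'=b}\wedge^i\Lambda^*\otimes\Sym^{i'}\Lambda^*.\]
This also holds for $p=2$: classes of degree one have square zero, because $\binom{p^{2s}}2=0$ in $A$. Filter $M$ by the degree of polynomials. The graded pieces are $M_j=\Hom(Z,\Sym^jV)$ for $0\leq j\leq k$, and $\Lambda$ acts trivially on them.

The central element $1+p\in G$ acts on $\wedge^i\Lambda^*\otimes\Sym^{i'}\Lambda^*\otimes M_j$ by $(1+p)^{m-j-i-i'}$, and it acts trivially on $G$-cohomology. For $i+2i'\leq n$, the exponent vanishes only when $(i,i',j)=(n,0,k)$. The $G$-cohomology of all the other terms is therefore killed by a constant. The Hochschild--Serre spectral sequence now gives Item (1). It also shows that a constant kills the kernel of
\[\rH^n(Q,M)\to(\wedge^n\Lambda^*\otimes M_k)^G.\]

We have $\wedge^n\Lambda^*\otimes M_k=\Pi/p^s$, where $\Pi$ is the finite free $\cO_C$-representation of $\GL_n(\cO_F)$ defined by the same formulas from $\cO_F^n$. Its invariants $\Pi_0$ have rank one. Indeed, $\Hom_{\Zp}(\cO_F^n,C)$ decomposes according to the embeddings of $F$ into $C$. These embeddings are linearly independent, so invariance under the scalars $\cO_F^\times$ forces all $n$ factors of the exterior power to belong to the given embedding. What remains of $\Pi[1/p]$ is the endomorphism algebra of the irreducible representation $\Sym^k$, and Schur's lemma applies.

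Choose $g_1,\dots,g_l\in\GL_n(\cO_F)$ whose common fixed module is $\Pi_0$. The injection $(g_i-1)_i:\Pi/\Pi_0\to\Pi^l$ has a left inverse after inverting $p$. So some constant multiplies $(\Pi/p^s)^G$ into the cyclic module $\Pi_0/p^s$. In a cyclic $\cO_C$-module, one of any two elements is a multiple of the other. We conclude that there is a constant $c$ such that, for any $\xi_1,\xi_2\in\rH^n(Q,M)$, one of $c\xi_1$ and $c\xi_2$ is a multiple of the other.

Now let $\xi\in\rH^n(Q,M)$. By Lemma \ref{lem:cycle}, $\langle\Xi,z\rangle$ is a unit. So we can write $\xi=a\Xi+\xi'$ with $\langle\xi',z\rangle=0$. If $c\xi'=a'c\,\Xi$, then pairing with $z$ gives $a'c=0$ in $A$. If $c\,\Xi=a'c\xi'$, it gives $c=0$ in $A$. In either case $c\xi'=0$, and Item (2) follows from \eqref{eq:top}.

Finally, $q>2$ and the central subgroup $\mu_{q-1}\subset G$ acts on $V^\vee$ with weight $1$. Hence $\rH^*(G,V^\vee)=0$ and $\rH^1(Q,V^\vee)=\Hom_G(\Lambda,V^\vee)$. An equivariant additive map is $\cO_F$-linear, since $\cO_F^\times$ generates $\cO_F$ additively. As it commutes with $G$, it is a multiple of the tautological map $\Lambda\to V^\vee$. Up to sign, the tautological map is the class of $P_1$.\qed

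\section{Optimality of the d\'ecalage}\label{sec:optimal}

All the non-existence statements follow from the next theorem.

\begin{thm}\label{thm:example}
Let $n\geq1$, $k\geq0$ and $m=n+k$, and let $\epsilon\in\cO_C$ divide $\rho$. Assume that
\[p\nmid\binom{m-1}{k}\qquad\text{and}\qquad\epsilon^n\nmid e^m/m!.\]
Then there are a smooth projective lifted $\X$ of dimension $n+1$ and a small Higgs bundle $(\cH,\theta)$ on $\X$ with the following properties.
\begin{enumerate}
\item[(1)] All products of $k+1$ components of $\theta$ vanish. If $k=0$, then $(\cH,\theta)=(\cO_\X,0)$.
\item[(2)] Let $\mathcal Z^n$ be the sheaf of $n$-cocycles of $\HIG(\cH,\theta)$. There is no morphism $\psi:\mathcal Z^n[-n]\to\rR\nu_*\cL$ in $D(\X)$ such that the maps $\epsilon^n\psi$ and $\can$ from $\mathcal Z^n$ to $\rR^n\nu_*\cL$ agree modulo $p$-power torsion.
\end{enumerate}
If $K$ is absolutely unramified, $\X$ and its lifting come from a scheme over $\mathrm W(\overline{\mathbb F}_p)$.
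\end{thm}

\subsection{The construction of the example}

We first choose the base field. Take an Eisenstein polynomial defining $K$, and replace each non-zero coefficient by the power of $p$ of the same valuation. The valuation of the derivative at a root depends only on the valuations of the coefficients. So we obtain a finite extension $F_0\subset C$ of $\Qp$ whose different has the same valuation as that of $K$. Let $F/F_0$ be unramified, with $q=p^h$ elements in its residue field and absolute ramification index $e_F$. Let $0\neq\delta\in\mathfrak m_C$. We take $h>m+n$ so large, and $\nu_p(\delta)$ so small, that
\begin{equation}\label{eq:choice}
(k+1)\nu_p(\delta)+\frac{m}{e_F(q-1)}<n\,\nu_p(\epsilon)-\nu_p(e^m/m!).
\end{equation}
The right hand side is positive by assumption. The construction below depends on an integer $s>\nu_p(\delta\rho)$, which will be taken large at the end. We use the notation of \S\ref{sec:group}.

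Let $\breve\cO\subset\cO_C$ be the ring of integers of the completed maximal unramified extension of $F$. The ring $\mathrm A_2$ is the pushout of the first-order thickening of $\cO_C$ given by $\mathrm A_{\inf}$ along $e^{-1}\cO_C(1)\subset\rho^{-1}\cO_C(1)$. It therefore depends only on $\nu_p(\rho)$, and it agrees with the corresponding ring for $\breve\cO$. Thus $\mathrm A_2$ is an $\breve\cO$-algebra, and every smooth $\breve\cO$-scheme gives a lifted formal scheme over $\cO_C$.

Let $\cG$ be a Lubin--Tate formal $\cO_F$-module over $\breve\cO$. Fix generators of its Tate module and of its module of invariant differentials. Put
\[\cN=\cG[p^{2s}]^n,\qquad\cQ=\cN\rtimes G.\]
These are finite flat group schemes, with $\cN(C)=\Lambda$ and $\cQ(C)=Q$. The module $\omega_\cN$ of invariant differentials is free of rank $n$ over $\breve\cO/p^{2s}$. We identify the representation $\omega_\cN\otimes A$ with $V$, so that $x_j$ corresponds to the differential of the $j$-th factor.

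We apply the Godeaux--Serre--Raynaud construction; see \cite[4.2.3]{Ray} and \cite[\S2.2]{BMS}. It gives a linear action of $\cQ$ on a projective space $\mathbb P$ over $\breve\cO$ which is free on an open subset $W$, whose complement has codimension $>n+1$ in each fiber. The quotient $\mathbb P/\cQ$ is projective. The quotients $W/\cQ$ and $S=W/\cN$ are smooth, and $S\to W/\cQ$ is an \'etale $G$-torsor.

As $W\to S$ is a generically \'etale $\cN$-torsor, there is a $\cQ$-equivariant exact sequence
\[0\to\Omega^1_S|_W\to\Omega^1_W\to\omega_\cN\otimes\cO_W\to0.\]
Locally, choose a basis $(\eta_j)$ of $\Omega^1_W$ whose first $n$ members map to the given basis of $\omega_\cN$, and whose other members map to $0$. Then $\Omega^1_S|_W$ has the basis $p^{2s}\eta_j$ ($j\leq n$), $\eta_j$ ($j>n$). Consider the equivariant subsheaf
\[E=p^{2s}\Omega^1_W+p^s\Omega^1_S|_W\subset\Omega^1_S|_W.\]
It has the basis $p^{2s}\eta_j$ ($j\leq n$), $p^s\eta_j$ ($j>n$). So $E/p^s$ is the direct sum of the images of the two terms. The first image is identified with $(\omega_\cN/p^s)\otimes\cO_W$ by sending $p^{2s}\eta$ to the class of $\eta$, and it maps isomorphically onto a subbundle of $\Omega^1_S|_W/p^s$. The second image maps to zero there. All of this descends to $W/\cQ$.

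Fix a closed point of the special fiber of $W/\cQ$. Choose an $(n+1)$-dimensional subspace of its tangent space on which the above rank $n$ subbundle of forms remains of rank $n$. Cut $\mathbb P/\cQ$ down to relative dimension $n+1$ by hypersurfaces of large degree, whose reductions are general among those passing through the point and tangent to the subspace. By Bertini's theorem, the result is a smooth projective $\breve\cO$-scheme contained in $W/\cQ$, with the prescribed tangent space. Let $\X$ be the associated lifted formal scheme over $\cO_C$. Its generic fiber is $X=Y/Q$, where $Y\subset\mathbb P_C$ is a smooth complete intersection of dimension $n+1$ on which $Q$ acts freely.

On $\X$ we now have a vector bundle $E$, a map $E\to\Omega^1$, and a decomposition
\[E/p^s=\cV\oplus\cV'.\]
Here $\cV$ is the bundle over $\cO_\X/p^s$ attached to the $G$-module $V$, and $\cV'$ maps to zero in $\Omega^1/p^s$. We define
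\[\cH=\bigoplus_{j=0}^k\Gamma^jE,\qquad\theta(v^{[j]})=\delta\,v^{[j-1]}\otimes v,\]
where $\theta$ is extended as a derivation and the last $v$ is mapped to $\Omega^1$. This is a small Higgs bundle, and it satisfies Item (1) of Theorem \ref{thm:example}.

Finally, choose a chart $\U$ in the $G$-cover of $\X$, around a point above the fixed point. After shrinking $\U$, we may choose a basis $(v_j)$ of $E|_\U$ such that, modulo $p^s$, we have $v_j=x_j\in\cV$ for $j\leq n$ and $v_j\in\cV'$ for $j>n$. Let $\varsigma_j\in\Omega^1(\U)$ be the image of $v_j$. By the choice of the tangent space,
\begin{equation}\label{eq:primitive}
\varsigma:=\varsigma_1\wedge\dots\wedge\varsigma_n\not\equiv0\pmod{\mathfrak m_C}.
\end{equation}

\subsection{Three lemmas}
Each of the $Q$-modules $N=A,V,V^\vee,Z,P_k,M$ has the form $N_0\otimes_{\cO_F}\cO_C$, with $N_0$ finite free over $\cO_F/p^s$. The torsor $Y\to X$ turns $N_0$ into a local system on $X$, and we put $\widetilde N=N_0\otimes_{\cO_F}\Op$. For example, $\widetilde A=\Op/p^s$ and $\widetilde V=\cV\otimes\Op$.

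\begin{lem}\label{lem:global}
For $i\leq n$, pullback and multiplication by the powers of the hyperplane class give an almost isomorphism
\[\bigoplus_{l\geq0}\rH^{i-2l}(Q,N)\to\rH^i(X,\widetilde N).\]
\end{lem}
\begin{proof}
The action on $\mathbb P$ is linear, so $\cO(1)$ descends to $X$. By the weak Lefschetz theorem, the powers of its Chern class form a basis of $\rH^*(Y_\et,\mathbb Z/p^s)$ in degrees $\leq n$. The Leray--Hirsch argument then gives $\bigoplus_l\rH^{i-2l}(Q,N_0)\cong\rH^i(X_\et,N_0)$ for $i\leq n$.

Scholze's primitive comparison theorem \cite[Theorem 5.1]{Sch1} says that $\rH^i(X_\et,\mathbb L)\otimes\cO_C/p\to\rH^i(X,\mathbb L\otimes\Op/p)$ is an almost isomorphism for every $\mathbb F_p$-local system $\mathbb L$. By d\'evissage, the map $\rH^i(X_\et,N_0)\otimes_{\cO_F}\cO_C\to\rH^i(X,\widetilde N)$ is also an almost isomorphism.
\end{proof}

Next we recall the period of $\cG$. By Tate's duality \cite{Tat}, each $b$ in the inverse different of $F$ defines a homomorphism $\varphi_b:\cG\to\mu_{p^\infty}$ over $\cO_C$ which induces $\mathrm{Tr}_{F/\Qp}(b\,\cdot)$ on Tate modules. Its derivative at the origin is $\cO_F$-linear in $b$, so it equals $b\beta$ for some $\beta\in\cO_C$. When $b$ is a generator, this derivative has valuation $\frac1{p-1}-\frac1{e_F(q-1)}$ \cite[Lemma 3.4 and Appendix]{ST}. Hence
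\begin{equation}\label{eq:period}
\nu_p(\rho/\beta)=\frac1{e_F(q-1)}.
\end{equation}
Over $U$, the torsor $Y\to X$ is reduced to $\Lambda$. So the $x_j\in\rH^1(\Lambda,A)$ give classes in $\rH^1(U,\Op/p^s)$.

\begin{lem}\label{lem:local}
After shrinking $\U$, each $x_j$ is the reduction of a class in $\rH^1(U,\Op)$ whose symbol is congruent to $\pm\beta\varsigma_j$ modulo $p^s$.
\end{lem}
\begin{proof}
Let $(a_l)$ be a $\Zp$-basis of $\cO_F$, and let $(a_l^*)$ be the dual basis for the trace form. Then $a=\sum_la_l\mathrm{Tr}(a_l^*a)$ for all $a\in\cO_F$, and $\sum_la_la_l^*=1$.

Push out the $\cN$-torsor $W\to S$, taken over $\cO_C$, along $\varphi_{a_l^*}$ on the $j$-th factor. Zariski locally, the resulting $\mu_{p^{2s}}$-torsor is the Kummer torsor of a unit $u_l$. On $W$ we have $u_l=g_l^{p^{2s}}$, where $\cN$ acts on the unit $g_l$ through this character. The image of $\dlog g_l$ in $V\otimes\cO_W$ is therefore $a_l^*\beta x_j$. By the description of $\cV$, the form $\dlog u_l=p^{2s}\dlog g_l$ restricts on $\U$ to $a_l^*\beta\varsigma_j$ modulo $p^s$.

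Let $[u_l]$ be the Kummer class of $u_l$. The class $\sum_la_l[u_l]$ reduces to $\pm x_j$. Its symbol is $\sum_la_l\,\dlog u_l$, which is congruent to $\beta\varsigma_j$ modulo $p^s$.
\end{proof}

On $\U$, let $\pr:(\cH,\theta)\to(\cO_\U,0)$ take the coefficient of $v_1^{[k]}$ in the monomial basis. This is a morphism of Higgs bundles. We also write $\pr$ for the induced map $\cL|_U\to\Op|_U$.

\begin{lem}\label{lem:map}
There are an element $\mu\in\cO_C$ with $\nu_p(\mu)=\nu_p(\delta\rho/\beta)$ and an $\Op$-linear map $\varpi:\cL\to\widetilde P_k$ on $X$ such that, on $U$, the coefficient of $x_1^k$ in $\varpi$ is $\frac{(-e\mu)^k}{k!}\,\pr$.
\end{lem}
\begin{proof}
Pull back the extension \eqref{eq:Faltings}, reduced modulo $p^s$, along $\cV\to\Omega^1/p^s$. This gives a class in $\rH^1(X,\widetilde{V^\vee})$. By Lemma \ref{lem:global} and the last assertion of Proposition \ref{prop:group}, $\delta$ times this class equals $\mu$ times the class of $\widetilde P_1$, for some $\mu\in\cO_C$. Evaluate this equality on $x_1$ over $U$ and take symbols. By \eqref{eq:action} and Lemma \ref{lem:local}, we get $\delta\rho\varsigma_1\equiv\pm\mu\beta\varsigma_1\pmod{p^s}$. Now \eqref{eq:primitive} and $s>\nu_p(\delta\rho)$ give $\nu_p(\mu\beta)=\nu_p(\delta\rho)$.

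Fix an isomorphism of extensions realising the equality of classes, and recall that $E\to\Omega^1/p^s$ factors through the projection to $\cV$. Each local splitting $\sigma$ of \eqref{eq:Faltings} then gives a linear map $\kappa_\sigma:E\otimes\Op\to\widetilde P_1$ which lifts $\mu$ times the projection to $\widetilde V$. For a linear form $\chi:\Op\otimes\Omega^1\to\Op$, these maps satisfy
\[\kappa_{\sigma+\chi}(v)=\kappa_\sigma(v)+\delta\chi(v).\]
Using the trivialisation $\ell_\sigma$ of \S\ref{sec:comparison}, with $\lambda=e$, define
\[\varpi\Big(\ell_\sigma\Big(\prod_iv_i^{[j_i]}\Big)\Big)=\prod_i\frac{(-e)^{j_i}}{j_i!}\,\kappa_\sigma(v_i)^{j_i}\]
for local sections $v_i$ of $E$. This is well defined for a given $\sigma$, because $e$ has divided powers in $\cO_C$. On the other hand, $\ell_{\sigma+\chi}$ is $\ell_\sigma$ composed with the substitution $v^{[j]}\mapsto(v-e\delta\chi(v))^{[j]}$. The binomial formula shows that $\varpi$ does not depend on $\sigma$, so it is defined on all of $X$.

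For our basis on $\U$, the polynomial $\kappa_\sigma(v_j)$ is $\mu x_j$ plus a term of degree zero if $j\leq n$, and it has degree zero if $j>n$. This gives the coefficient of $x_1^k$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:example}}
Suppose that a morphism $\psi$ as in Item (2) exists, and put $f=\rho e/\epsilon$. Let
\[Z(E)=\ker\big(\Gamma^kE\otimes\wedge^nE\to\Gamma^{k-1}E\otimes\wedge^{n+1}E\big).\]
The Koszul complex $\Gamma^mE\to\Gamma^{m-1}E\otimes E\to\dots\to\wedge^mE$ is exact. So $Z(E)$ is a vector bundle whose formation commutes with base change. It maps to $\mathcal Z^n$, and hence $\psi$ gives a class in
\[\Hom_{D(\X)}(Z(E)[-n],\rR\nu_*\cL)=\rH^n(X,Z(E)^\vee\otimes\cL).\]
As $\wedge^{n+1}\cV=0$, we have $\Gamma^k\cV\otimes\wedge^n\cV\subset Z(E)/p^s$. Applying $\varpi$ and restricting to this subbundle, we obtain a class $\xi\in\rH^n(X,\widetilde M)$. We compute $\tp(\xi|_U)\in\rH^n(U,\Op/p^s)$ in two ways.

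First, the section $\omega=v_1^{[k]}\otimes v_1\wedge\dots\wedge v_n$ of $Z(E)$ lifts $x_1^{[k]}\otimes dx$. By Lemma \ref{lem:map}, $\tp(\xi|_U)$ is the reduction of
\[\frac{(-e\mu)^k}{k!}\,\pr(\psi(\omega))\in\rH^n(U,\Op).\]
By the hypothesis on $\psi$ and the functoriality of $\can$, the classes $\epsilon^n\pr(\psi(\omega))$ and $\can(\varsigma)$ have the same symbol. So \eqref{eq:symbol} gives $\smb(\pr(\psi(\omega)))=\pm f^n\varsigma$.

Second, $\delta\xi$ lies in the image of the map of Lemma \ref{lem:global}. The terms with $l\geq1$ are killed by the constant $c$ of Proposition \ref{prop:group}(1). By Proposition \ref{prop:group}(2), there is an $a\in\cO_C$ with
\[c\,\delta\cdot\tp(\xi|_U)=c\,a\,\frac{m!}{k!}\;x_1\cup\dots\cup x_n.\]
By Lemma \ref{lem:local}, the cup product is the reduction of a class in $\rH^n(U,\Op)$ whose symbol is $\pm\beta^n\varsigma$ modulo $p^s$.

Two classes in $\rH^n(U,\Op)$ with the same reduction differ by a multiple of $p^s$. Taking symbols and using \eqref{eq:primitive}, we find
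\begin{equation}\label{eq:final}
\frac{c}{k!}\Big(\delta(e\mu)^kf^n\pm a\,m!\,\beta^n\Big)\in p^s\cO_C.
\end{equation}
By \eqref{eq:period} and Lemma \ref{lem:map},
\[\nu_p\Big(\frac{\delta(e\mu)^kf^n}{m!\,\beta^n}\Big)=(k+1)\nu_p(\delta)+\frac{m}{e_F(q-1)}+\nu_p(e^m/m!)-n\,\nu_p(\epsilon).\]
This is negative by \eqref{eq:choice}. So the element in \eqref{eq:final} has the valuation of its first term, which is finite and independent of $s$. For large $s$ this is a contradiction.

If $K$ is absolutely unramified, then so is $F$, and $\breve\cO=\mathrm W(\overline{\mathbb F}_p)$.\qed

\subsection{Proofs of Theorem \ref{thm:B} and Corollary \ref{cor:C}}

\begin{proof}[Proof of the non-existence statements in Theorem \ref{thm:B}]
The Higgs complexes of $\theta$ and $\epsilon\theta$ have the same cocycles. So an $\epsilon$-comparison in degrees $\leq n$ gives a morphism $\psi$ as in Theorem \ref{thm:example}(2). Note also that if $m$ is a power of $p$, then $p\nmid\binom{m-1}k$ for $0\leq k<m$, and $\nu_p(e^m/m!)=\nu_p(e)$.

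(1) If $\epsilon^n\nmid e$, apply Theorem \ref{thm:example} with any $k\geq0$ such that $n+k$ is a power of $p$.

(2) Suppose that $\epsilon^i\nmid e^i/i!$ for some $i\leq n$. Take $\X$ from Theorem \ref{thm:example} in degree $i$, with $k=0$, and put $f=\rho e/\epsilon$. By \S\ref{ssec:notation}(a) and (c), a splitting of $\tau^{\leq n}\Leta_f\rR\nu_*\Op$ would give a morphism $\Omega^i[-i]\to\rR\nu_*\Op$ whose symbol is multiplication by $f^i$. By \eqref{eq:symbol}, this morphism or its negative is excluded by Theorem \ref{thm:example}.

(3) Apply Theorem \ref{thm:example} with $\epsilon=e$, $n=p-r+1\geq2$ and $k=r-1$, so that $m=p$. The resulting Higgs bundle has no $e$-comparison in degrees $\leq p-r+1$. The nilpotency length of $e\theta$ modulo $p$ is at most $r$. It cannot be smaller, by the existence statement of Item (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
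Take $K$ absolutely unramified, so that $\rho=e$. A scalar kills the connecting morphism if and only if multiplication by it on $\mathcal H^n(\widetilde\Omega)=\Omega^n$ is induced by a morphism $\Omega^n[-n]\to\widetilde\Omega$.

By Theorem \ref{thm:B}(2), $\tau^{\leq1}\widetilde\Omega$ splits for every liftable $\X$. Compose the $n$-fold cup product of a splitting with the antisymmetrization $\Omega^n\to(\Omega^1)^{\otimes n}$. This shows that $n!$ kills the class, and there is nothing more to prove if $n<p$.

If $n\geq p$, put $a=\nu_p(n!)-1$ and choose $\epsilon$ with $\epsilon^n=e^n/p^a$. Then $\epsilon\in\cO_C$ divides $e$, and $\epsilon^n\nmid e^n/n!$. Take $\X$ from Theorem \ref{thm:example}, with $k=0$. If $p^a$ killed the class, there would be a morphism $\Omega^n[-n]\to\widetilde\Omega\to\rR\nu_*\Op$ with symbol $p^ae^n=(\rho e)^n/\epsilon^n$. By \eqref{eq:symbol}, this contradicts Theorem \ref{thm:example}.
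\end{proof}

\end{document}
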